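\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Nonparametric Identification of Simultaneous Equations\\ with Discrete Instruments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider simultaneous equations in which each endogenous variable is an unknown, nonseparable function of the other endogenous variables, of one shock, and of one instrument excluded from the other equations. The shocks may be dependent, and no index structure is imposed. We show that instruments with finite support generically identify the whole system. Suppose that the structural functions are twice continuously differentiable and that the density of the shocks has a H\"older continuous gradient. Then binary instruments suffice with three or more equations. With two equations, one binary and one three-valued instrument suffice. For infinitely differentiable structural functions, $J+1$ values per instrument suffice in a system of $J$ equations, if the density is analytic or belongs to an analytic parametric family. These results give a generic positive answer, with discrete instruments, to the question of Benkard and Berry (2006) on the identifying power of classical exclusion restrictions. An example shows that genericity cannot be dispensed with.

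\bigskip\noindent
\textbf{Keywords:} identification, simultaneous equations, nonseparable models, exclusion restrictions, discrete instruments, genericity.
\end{abstract}

\section{Introduction}

Simultaneous equations are the standard way to model variables that are determined jointly, such as prices and quantities or the actions of competing firms. Their classical identification strategy relies on exclusion restrictions. A variable that moves supply but not demand traces out the demand curve, and conversely. In a linear system, one binary instrument per equation is enough to recover all coefficients.

\medskip
Much less is known without linearity. \citet{Brown83} and \citet{Roehrig88} proposed general identification theorems for nonlinear systems, but \citet{BB06} found an error in their proofs and gave a counterexample. They conjectured that classical exclusion restrictions might restore some of the conclusions. The positive results obtained since then restrict the way instruments enter the model. In the leading case, each instrument enters its equation through an additive index that it shares with the shock \citep{Matzkin08,Matzkin15,BH18}. An instrument must then be a perfect substitute for the shock, which rules out, for instance, a policy that rotates demand curves while the shock translates them. These results also need continuous instruments, whereas policy regimes, seasons and experimental arms take few values.

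\medskip
In this paper, we remove both requirements. Each equation is an unknown function of all endogenous variables, of its own shock and of its own instrument. The joint distribution of the shocks is unknown, and the instruments have finite support. We show that the structural functions and the copula of the shocks are generically point identified. Our main theorem applies as soon as the data contain more conditional densities than the model contains structural functions. With at least three equations, this is the case if all instruments are binary. With two equations, it is the case if one of them takes a third value.

\medskip
The idea is to compare the conditional densities of the endogenous variables at a common point. Each of them is the product of the density of the shocks and a Jacobian determinant. By the exclusion restrictions, a given structural function enters many of these determinants, and the determinants therefore satisfy differential identities. These identities single out linear combinations of the scores from which the second derivatives of the structural functions cancel. Such combinations are more regular than the others, so they can be recognized in the data. Their weights turn out to reveal the slope of every structural equation at the point considered. A quantile--quantile transform then delivers the structural functions.

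\medskip
Besides exogeneity of the instruments and uniqueness of the equilibrium, the argument uses two conditions. First, the density of the shocks must be slightly more regular than the Jacobian. A H\"older continuous gradient is enough when the structural functions are twice continuously differentiable. Second, we need a rank condition: the slopes of the equations are in general position, and their second derivatives do not become more regular when combined linearly. We prove that this condition is generic. Some condition of this kind is unavoidable, since even a linear system may fail to be identified within our class of models.

\medskip
The closest papers are those of \citet{Matzkin08} and \citet{BH18}, from which we borrow the idea of differentiating the log-density to separate the Jacobian from the distribution of the shocks. Their differentiation with respect to the instruments is not available here. With discrete instruments, \citet{Torgovitsky15} and \citet{DF15} identify nonseparable triangular systems, where there is no feedback between the equations. We know of no published counterpart of their results for nonseparable simultaneous systems. Learning from a lack of smoothness is familiar from regression kink designs \citep{CLPW15}, and generic identification has been studied in other models by \citet{McManus92} and \citet{EHN04}.

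\medskip
We also give three extensions. The first two show that identification does not hinge on the structural functions being irregular. They cover parametric distributions of the shocks, such as a Gaussian copula with unknown correlations, and arbitrary analytic densities. The third allows instruments with richer supports, including continuous ones.

\medskip
Section 2 presents the model and the main theorem. Section 3 contains the extensions, and Section 4 lists what remains open. Proofs not given in the text are in the appendix.

\section{Model and Main Identification Results}

\subsection{Assumptions}

We observe endogenous variables $Y=(Y_1,\dots,Y_J)\in\R^J$, with $J\ge2$, and instruments $Z=(Z_1,\dots,Z_J)$. They are related to unobserved shocks $U=(U_1,\dots,U_J)$ by
\begin{equation}\label{eq:model}
U_j=r_j(Y,Z_j),\qquad j=1,\dots,J.
\end{equation}
This is the inverse form of a system $Y_j=m_j(Y_{-j},Z_j,U_j)$ in which $m_j$ is strictly increasing in $U_j$. Any other exogenous covariates are held fixed. We write $r_j^v=r_j(\cdot,v)$ and $r(y,z)=(r_j^{z_j}(y))_{j\le J}$. We fix an integer $s\ge2$ and a number $\alpha\in(0,1]$. The leading case is $s=2$.

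\begin{assumption}\label{a:eq}
(unique equilibrium and monotonicity) For every $z$ in the support of $Z$, $r(\cdot,z)$ is a $C^s$ diffeomorphism of $\R^J$ with positive Jacobian determinant. Moreover, $\partial r_j^{z_j}/\partial y_j>0$ for all $j$.
\end{assumption}

\begin{assumption}\label{a:exo}
(exogeneity) $U$ is independent of $Z$. It has a positive density $f$ of class $C^{s-1}$, whose derivatives of order $s-1$ are locally $\alpha$-H\"older.
\end{assumption}

We call \emph{structure} a pair $(r,f)$ satisfying these two assumptions. Let $a_j^v=\nabla r_j^v(y)$, and let $R_z$ be the matrix with rows $(a_j^{z_j})^\top$. The density of $Y$ given $Z=z$ is
\begin{equation}\label{eq:density}
p(y|z)=f(r(y,z))\,\det R_z(y).
\end{equation}
Two structures are observationally equivalent if they generate the same function $p$. As usual, each shock can at best be recovered up to its scale of measurement. We thus say that $(r,f)$ is \emph{identified} if, for every observationally equivalent $(\tilde r,\tilde f)$, there are increasing functions $\varphi_j$ such that
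\begin{equation}\label{eq:ident}
\tilde r_j^v=\varphi_j\circ r_j^v\quad\text{for all } j \text{ and } v.
\end{equation}
In that case the data determine the ranks $F_{U_j}(r_j(y,z_j))$ and the copula of $U$. They therefore determine each unit's structural equations and its equilibrium under every value of the instruments.

\begin{assumption}\label{a:order}
(order condition) The support of $Z$ is $\cZ_1\times\dots\times\cZ_J$, where $\cZ_j$ has $K_j\ge2$ elements, and $\prod_jK_j>\sum_jK_j$.
\end{assumption}

The product counts the observed densities, and the sum counts the functions $r_j^v$. The inequality fails only if $J=2$ and both instruments are binary.

\medskip
We work with small subsets of the support, which we call \emph{blocks}. If $J=2$, a block is the product of three values of one instrument and two values of the other. If $J\ge3$, three instruments take two values each in a block, and the others are fixed. We say that the vectors $(a_j^v)$ are in \emph{general position} if the following holds:
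\begin{itemize}
\item[(a)] any $J$ of them are linearly independent;
\item[(b)] if $J\ge3$, consider a block and, for each of its three varying instruments $Z_j$, the vector product $t_j$ of the two gradients of equation $j$ and of the $J-3$ gradients of the fixed equations. Then the three vectors $t_j$ are linearly independent.
\end{itemize}
Finally, a function $g$ is $\alpha$-H\"older at $y$ if $g(x)-g(y)=O(|x-y|^\alpha)$ as $x\to y$.

\begin{assumption}\label{a:rank}
(rank condition) For all $y$ in a dense subset of $\R^J$:\\
(i) the vectors $(a_j^v)$ are in general position at $y$;\\
(ii) no nontrivial linear combination of the partial derivatives of order $s$ of the functions $r_j^v$ is $\alpha$-H\"older at $y$.
\end{assumption}

Part (i) requires the instruments to change the slopes of the equations. Part (ii) says that the structural functions are no smoother than Assumption \ref{a:eq} requires, and that their highest derivatives fluctuate in unrelated ways. We impose Assumption \ref{a:rank} on the true structure only. The competing structures need not satisfy it.

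\subsection{Examples}

\subsubsection{Supply and Demand}

Let $Y=(Q,P)$ be log quantity and log price, with
\[
Q=D(P,Z_1,U_1),\qquad P=S(Q,Z_2,U_2).
\]
If $D$ decreases with $P$, $S$ increases with $Q$, and both increase with their shock, with nonzero derivatives, then the sign conditions in Assumption \ref{a:eq} hold. Assumption \ref{a:order} holds if, say, $Z_1$ is a weekday indicator and $Z_2$ records three states of the weather. Through each point $(q,p)$ there are then two demand curves and three supply curves, one for each value of the relevant instrument. Assumption \ref{a:rank}-(i) requires these five curves to have different slopes. The demand and supply shocks may be dependent, and both may affect the elasticities.

\subsubsection{Linear Systems}\label{sub:linear}

Let $r(y,z)=Ay-z$, where $A$ has a positive diagonal and a positive determinant, and where the instruments take integer values. Let $\Psi(u)=(u_1+\eps\sin(2\pi u_2),u_2,\dots,u_J)$ and $\tilde r=\Psi\circ r$. Then
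\[
\tilde r_1(y,z_1)=(Ay)_1-z_1+\eps\sin\bigl(2\pi(Ay)_2\bigr)
\]
does not depend on $z_2$, so $\tilde r$ satisfies the exclusion restrictions. It also satisfies Assumption \ref{a:eq} for small $\eps\neq0$. Since $\Psi$ has unit Jacobian, $(\tilde r,f\circ\Psi^{-1})$ is observationally equivalent to $(r,f)$, although \eqref{eq:ident} fails. This holds for any number of instrument values, and all primitives are analytic if $f$ is. Assumptions \ref{a:eq}--\ref{a:order} alone therefore cannot give identification. A similar periodic ambiguity arises in triangular models \citep{DF15}.

\subsection{Main Identification Results}

We proceed in three steps. We first identify the combinations of scores in which the highest derivatives of $r$ cancel. We then read off the slopes of the equations, and finally recover the structural functions.

\medskip
Let $e_j(z)$ be the $j$-th column of $R_z^{-1}$. This vector is the response of the equilibrium to the $j$-th shock. It is orthogonal to $a_l^{z_l}$ for all $l\ne j$, so its direction does not depend on $z_j$. For two vectors $b$ and $c$, we let $b\odot c=(bc^\top+cb^\top)/2$. We identify this matrix with the product of the linear forms $\xi\mapsto\xi^\top b$ and $\xi\mapsto\xi^\top c$. Unique factorization of polynomials then shows that, if $b_0$ and $b_1$ are linearly independent,
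\begin{equation}\label{eq:ufd}
b_1\odot c_0=b_0\odot c_1\iff (c_0,c_1)=\kappa\,(b_0,b_1)\ \text{ for some }\kappa\in\R.
\end{equation}

\subsubsection{Step 1: Identification of the Regular Combinations of Scores}

Let $\mathsf D=\partial^{s-2}/\partial y_1^{s-2}$ and $\sigma_z(y)=\nabla\mathsf D\log p(y|z)$. When $s=2$, $\sigma_z$ is the usual score. Fix a block $B$ and a point $y$, and consider weights $w=(w_z)_{z\in B}$ with $w_z\in\R^J$. Define
\[
\cA_B(y)=\Bigl\{w:\ x\mapsto\sum_{z\in B}w_z^\top\sigma_z(x)\text{ is $\alpha$-H\"older at }y\Bigr\}.
\]
This linear space depends on the data only. Its structural counterpart is
\[
\cN_B(y)=\bigl\{w:\ C_j^v(w)=0\text{ for all }j,v\bigr\},\qquad C_j^v(w)=\sum_{z\in B:\,z_j=v}w_z\odot e_j(z),
\]
where the $e_j(z)$ are evaluated at $y$. It depends only on the gradients $(a_j^v)$ at $y$.

\begin{lemma}\label{l:regular}
Every structure satisfies $\cN_B(y)\subset\cA_B(y)$. The two spaces are equal if Assumption \ref{a:rank}-(ii) holds at $y$.
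\end{lemma}

\begin{proof}
The formula for the derivative of a determinant gives $\nabla\log\det R_z=\sum_j(\nabla^2r_j^{z_j})\,e_j(z)$. Let $H_j^v=\nabla^2\mathsf Dr_j^v$. By \eqref{eq:density},
\[
\sigma_z=\sum_jH_j^{z_j}e_j(z)+\eta_z,
\]
where $\eta_z$ is a smooth function of the derivatives of $r$ of order at most $s-1$ and of the derivatives of $\log f$ of order at most $s-1$, evaluated at $r(\cdot,z)$. Hence $\eta_z$ is locally $\alpha$-H\"older. Moreover, $e_j(z)$ is of class $C^1$ and $H_j^v$ is locally bounded. Therefore,
\[
\sum_{z\in B}w_z^\top\{\sigma_z(x)-\sigma_z(y)\}=\sum_{j,v}\operatorname{tr}\bigl[\{H_j^v(x)-H_j^v(y)\}\,C_j^v(w)\bigr]+O(|x-y|^\alpha).
\]
This proves the inclusion. The entries of $H_j^v$ on and above the diagonal are distinct derivatives of order $s$, and $C_j^v(w)$ is symmetric. Under Assumption \ref{a:rank}-(ii), the sum on the right is thus $O(|x-y|^\alpha)$ only if all the $C_j^v(w)$ vanish.
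\end{proof}

\subsubsection{Step 2: Identification of the Slopes}

The next lemma is purely algebraic. Let $d_J=1$ if $J=2$ and $d_J=3$ if $J\ge3$. Tildes indicate objects computed from a second family of vectors.

\begin{lemma}\label{l:slopes}
Let Assumption \ref{a:order} hold. Suppose that $(a_j^v)$ is in general position and that all the matrices $\tilde R_z$ are nonsingular. Then $\dim\cN_B=d_J\le\dim\tilde\cN_B$ for every block $B$. If $\cN_B=\tilde\cN_B$ for every block, then $\tilde a_j^v$ is a multiple of $a_j^v$ for all $j$ and $v$.
\end{lemma}

The inequality follows from the equality. Indeed, families in general position are dense, and the dimension of the kernel of a matrix cannot drop in a limit. We prove the other claims here for $J=2$, and in Appendix \ref{app:slopes} for $J\ge3$.

\medskip
Consider a block in which, say, $Z_1$ takes the values $i=0,1,2$ and $Z_2$ takes the values $v=0,1$. Let $\Delta_{iv}=\det R_{(i,v)}$. Then $e_1(i,v)=V_v/\Delta_{iv}$ and $e_2(i,v)=W_i/\Delta_{iv}$, where $V_v$ is $a_2^v$ rotated clockwise by a right angle and $W_i$ is $a_1^i$ rotated counterclockwise. Because $V_0$ and $V_1$ are independent, \eqref{eq:ufd} shows that the equations $C_1^i(w)=0$ are equivalent to
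\begin{equation}\label{eq:w}
w_{i0}=\mu_i\,e_1(i,1),\qquad w_{i1}=-\mu_i\,e_1(i,0)
\end{equation}
for some scalars $\mu_i$. For such weights,
\[
C_2^0(w)=V_1\odot G,\qquad C_2^1(w)=-V_0\odot G,\qquad\text{with }G=\sum_{i=0}^2\frac{\mu_iW_i}{\Delta_{i0}\Delta_{i1}}.
\]
The three vectors $W_i\in\R^2$ are pairwise independent. The solutions of $G=0$ thus form a line, and every nonzero solution has $\mu_i\neq0$ for all $i$. In particular, $\dim\cN_B=1$.

\medskip
Now suppose that $\tilde\cN_B=\cN_B$. Substituting \eqref{eq:w} into $\tilde C_1^i(w)=0$ gives
\[
e_1(i,1)\odot\tilde e_1(i,0)=e_1(i,0)\odot\tilde e_1(i,1).
\]
By \eqref{eq:ufd}, $\tilde e_1(i,v)=\kappa_i\,e_1(i,v)$ for $v=0,1$, with $\kappa_i\ne0$. Hence $\tilde a_2^v$ is orthogonal to $e_1(i,v)$, and so is a multiple of $a_2^v$. Furthermore, $\kappa_i\tilde a_1^i$ and $a_1^i$ both have inner product one with each of the independent vectors $e_1(i,0)$ and $e_1(i,1)$, so they are equal. Every value of each instrument appears in some block, and this proves the lemma for $J=2$.

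\medskip
Thus, in the supply and demand example, a single combination of the six scores is more regular than the others. Its weights give the slopes of all five curves through the point.

\subsubsection{Step 3: Identification of the Structural Functions}

The last step uses the quantile normalization of \citet{Matzkin03}.

\begin{lemma}\label{l:qq}
Suppose that two structures are observationally equivalent and that, for all $y$ in a dense set, each $\tilde a_j^v$ is a multiple of $a_j^v$. Then \eqref{eq:ident} holds.
\end{lemma}

\begin{proof}
By continuity the gradients are parallel everywhere, and by Assumption \ref{a:eq} they are positive multiples of each other. For each $z$, the map $\tilde r(\cdot,z)\circ r(\cdot,z)^{-1}$ therefore has a diagonal Jacobian with positive diagonal on $\R^J$. Its $j$-th component is an increasing function $\varphi_{j,z}$ of $u_j$ alone. Since both structures generate the same distribution of $Y$ given $Z=z$, $\varphi_{j,z}(U_j)$ has the distribution of $\tilde U_j$. Hence $\varphi_{j,z}=F_{\tilde U_j}^{-1}\circ F_{U_j}$, which does not depend on $z$.
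\end{proof}

We can now combine the three steps. Let $(\tilde r,\tilde f)$ be observationally equivalent to $(r,f)$, and let $y$ be a point at which Assumption \ref{a:rank} holds. Lemma \ref{l:regular}, applied to both structures, gives
\[
\tilde\cN_B(y)\subset\cA_B(y)=\cN_B(y).
\]
By Lemma \ref{l:slopes}, the space on the left has at least the dimension of the space on the right. They are thus equal, and the gradients are parallel at $y$. Lemma \ref{l:qq} then yields our main result.

\begin{theorem}\label{t:main}
Under Assumptions \ref{a:eq}--\ref{a:rank}, $(r,f)$ is identified.
\end{theorem}

The proof uses Assumption \ref{a:rank}-(ii) only through the equality $\dim\cA_B(y)=d_J$, which is a property of the distribution of the data. It is also constructive, since the slopes are obtained from $\cA_B(y)$ by solving linear equations.

\medskip
We next show that the rank condition is generic. We view $r=(r_j^v)_{j,v}$ as a $C^s$ map from $\R^J$ to $\R^{\sum_jK_j}$ and use the strong (Whitney) topology. The space of such maps is a Baire space, and the subset $\cR^s$ defined by Assumption \ref{a:eq} is open \citep[Chapter 2, Theorems 1.7 and 4.4]{Hirsch76}. The same is true for $s=\infty$. A set is residual if it contains a countable intersection of dense open sets.

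\begin{theorem}\label{t:generic}
Suppose that Assumption \ref{a:order} holds and that $2\le s<\infty$.\\
(i) The set of $r\in\cR^s$ that satisfy Assumption \ref{a:rank} for all $\alpha\in(0,1]$ is residual.\\
(ii) Every neighborhood of zero contains a map $g$ such that, for every $r\in\cR^s$, $r+cg$ satisfies Assumption \ref{a:rank} for all $\alpha\in(0,1]$ and all but countably many $c\in\R$.
\end{theorem}

Part (ii) is a measure-theoretic form of genericity, in the spirit of \citet{HSY92}. The exceptional set does not depend on $f$. For generic structural functions, the model is therefore identified whatever the dependence between the shocks.

\subsection{Relationship to Other Approaches}

\subsubsection{Comparison with Residual Index Models}

\citet{Matzkin08,Matzkin15} and \citet{BH18} study in particular systems in which $r_j(y,z_j)$ is the sum of a function of $y$ and a function of $z_j$. \citet{DM26} also rely on additive separability between endogenous and exogenous variables. The Jacobian in \eqref{eq:density} then does not depend on $z$, and it cancels from ratios of densities. Here, on the contrary, the variation of the Jacobian with $z$ is the source of identification. Index models belong to our class but violate Assumption \ref{a:rank}-(i), so the two sets of results are complementary. \citet{CGHP21} obtain identification in another way, by restricting the structural map to be an optimal transport and normalizing the distribution of the shocks.

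\subsubsection{Comparison with Triangular and Single-Equation Models}

In triangular systems, the conditional rank of the endogenous regressor identifies the first-stage shock. This is the starting point of \citet{IN09}, \citet{Torgovitsky15} and \citet{DF15}, and \citet{Gunsilius23} considers a multivariate version. Under simultaneity, such a control variable exists only under an additional separability condition \citep{BM14}. One may instead treat each equation separately, as in \citet{CH05} and \citet{CIN07}. Their completeness conditions cannot hold for unrestricted functions of a continuous regressor if the instrument has finite support, although \citet{Loh19} obtains generic results for a single equation with a discrete, fully independent instrument. Our argument is instead a full-information one. It exploits the fact that the same structural function reappears in several cells of the support.

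\section{Extensions}

\subsection{Parametric Distributions of the Shocks}

Assumption \ref{a:rank}-(ii) fails if $r$ is of class $C^{s+1}$. We now show that smooth structural functions are also generically identified, if we restrict the density further and let the instruments take a few more values.

\begin{assumption}\label{a:order2}
(order condition, smooth case) The support of $Z$ is $\cZ_1\times\dots\times\cZ_J$, where each $\cZ_j$ is finite and has at least $J+1$ elements.
\end{assumption}

Let $\{f_\theta:\theta\in\Theta\}$ be a family of positive densities, where $\Theta$ is an open subset of $\R^d$ and $(u,\theta)\mapsto f_\theta(u)$ is analytic. We allow $d=0$, which corresponds to a single density. The marginal distributions can be absorbed in $r$, so this restricts the copula only. Normal densities with unknown correlations are the leading example.

\medskip
Let $\tau_N(y)$ be the vector of Taylor coefficients of order at most $N$ of all the functions $r_j^v$ at $y$. We call a set \emph{thin} if it is contained in a countable union of compact sets, each of which lies in the zero set of a nonzero analytic function on a connected open set. Thin sets have Lebesgue measure zero.

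\begin{theorem}\label{t:param}
Suppose that Assumption \ref{a:order2} holds and that $f$ is positive and analytic. There are an integer $N\geq 2$, depending only on $J$ and $d$, and a thin set $\cX$, not depending on $r$, with the following property. If $r\in\cR^N$ and $\tau_N(y)\notin\cX$ for all $y$ in a dense set, then \eqref{eq:ident} holds for every observationally equivalent structure $(\tilde r,f_\theta)$ with $\tilde r\in\cR^N$ and $\theta\in\Theta$.
\end{theorem}

This is a rank condition of the classical kind. At each point, it excludes a null set of values of finitely many derivatives, and it does not require $r$ to be irregular or even nonanalytic. The proof compares the number of Taylor coefficients in the data with the number available to a competing structure, a device that goes back to the discussion of the thirteenth problem in \citet{Hilbert02}. A structure with wrong slopes would have to reproduce $2J+2$ arbitrary functions using only $2J+1$.

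\subsection{Analytic Densities}

The set $\cX$ in Theorem \ref{t:param} depends on the densities. Generic smooth functions nevertheless avoid all such sets at once, because they satisfy no analytic differential equation. We can therefore let the density be nonparametric again.

\begin{theorem}\label{t:analytic}
Suppose that Assumption \ref{a:order2} holds. There is a residual subset of $\cR^\infty$ such that, for every $r$ in this subset and every positive analytic density $f$, $(r,f)$ is identified among all structures with $\tilde r\in\cR^\infty$ and $\tilde f$ analytic.
\end{theorem}

\subsection{Instruments with Richer Supports}

Suppose now that the sets $\cZ_j$ are arbitrary subsets of Euclidean spaces. We then require every structure to have $r$ and $\nabla_yr$ continuous in $(y,z)$, so that the data determine $p(\cdot|z)$ at every point of the support $\cZ_1\times\dots\times\cZ_J$.

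\begin{theorem}\label{t:rich}
Suppose that two structures are observationally equivalent and that $\tilde r_j^v=\varphi_j\circ r_j^v$ for all $j$ and all $v$ in a nonempty subset $\cZ_j^0$ of $\cZ_j$. Then this equality holds for all $v\in\cZ_j$.
\end{theorem}

Thus it is enough that one of the previous theorems applies to one finite grid. No rank condition is needed at the other values of the instruments.

\section{Conclusion}

We have shown that one excluded instrument per equation, with very few values, generically identifies a nonseparable simultaneous system with dependent shocks. Three questions are left open. First, our results do not cover two equations with two binary instruments. Second, when the density of the shocks is nonparametric, we need it to belong to a more regular class than the Jacobian. We do not know whether generic identification persists if all primitives are only assumed to be $C^\infty$, or if all are analytic. Third, we have not studied estimation. Since identification rests on high-order local features of the densities, we expect nonparametric rates of convergence to be slow.

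\appendix
\bigskip
\begin{center}{\huge Appendix}\end{center}

\section{Proofs}

\subsection{Lemma \ref{l:slopes} for $J\ge3$}\label{app:slopes}

Consider a block in which $Z_1,Z_2,Z_3$ take the values $0$ and $1$, and let $a_4,\dots,a_J$ be the gradients of the fixed equations. Their orthogonal complement $W$ has dimension three, and $t_1,t_2,t_3$ is a basis of it. Let $\eps_1,\eps_2,\eps_3$ be the dual basis of $W^*$. For $j\le3$, let $\bar a_j^v\in W^*$ be the restriction of $x\mapsto x^\top a_j^v$ to $W$. The forms $\bar a_j^0$ and $\bar a_j^1$ are independent and vanish at $t_j$. They are thus a basis of $N_j=\operatorname{span}\{\eps_i:i\ne j\}$.

Define a cross product $W^*\times W^*\to W$ by $\eps_1\times\eps_2=t_3$, $\eps_2\times\eps_3=t_1$ and $\eps_3\times\eps_1=t_2$. Let $\Delta_z$ be the determinant of $(\bar a_1^{z_1},\bar a_2^{z_2},\bar a_3^{z_3})$ in the basis $(\eps_i)$. The vectors $e_1(z),e_2(z),e_3(z)$ lie in $W$ and form the basis dual to these three forms. Hence
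\[
e_1(z)=\bar a_2^{z_2}\times\bar a_3^{z_3}/\Delta_z,
\]
and similarly for $e_2(z)$ and $e_3(z)$ by cyclic permutation. Below we omit the sign $\odot$, and regard vectors as linear polynomials.

\medskip\noindent
\textbf{The space $\cN_B$.} We change coordinates from $(w_z)$ to eight vectors $\omega_{pqm}\in\R^J$, with $p\in\{2,3\}$, $q\in\{1,3\}$ and $m\in\{1,2\}$, through
\[
\sum_{z\in B}\frac{w_z}{\Delta_z}\otimes\bar a_1^{z_1}\otimes\bar a_2^{z_2}\otimes\bar a_3^{z_3}=\sum_{p,q,m}\omega_{pqm}\otimes\eps_p\otimes\eps_q\otimes\eps_m.
\]
The conditions $C_1^0(w)=C_1^1(w)=0$ are equivalent to $\sum_{q,m}\omega_{pqm}(\eps_q\times\eps_m)=0$ for $p=2,3$. Together with their analogues for $j=2$ and $j=3$, they read
\begin{align}
\omega_{212}t_3+\omega_{231}t_2-\omega_{232}t_1&=0,&\omega_{312}t_3+\omega_{331}t_2-\omega_{332}t_1&=0,\label{eq:c1}\\
\omega_{211}t_3-\omega_{311}t_2+\omega_{312}t_1&=0,&\omega_{231}t_3-\omega_{331}t_2+\omega_{332}t_1&=0,\label{eq:c2}\\
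-\omega_{211}t_3+\omega_{231}t_1+\omega_{311}t_2&=0,&-\omega_{212}t_3+\omega_{232}t_1+\omega_{312}t_2&=0.\label{eq:c3}
\end{align}
The left equation in \eqref{eq:c1} shows that $\omega_{231}t_2$ belongs to the prime ideal generated by $t_1$ and $t_3$. So $\omega_{231}\in\operatorname{span}(t_1,t_3)$. Likewise, the right equation in \eqref{eq:c2} and the left equation in \eqref{eq:c3} place $\omega_{231}$ in $\operatorname{span}(t_1,t_2)$ and in $\operatorname{span}(t_2,t_3)$. Thus $\omega_{231}=0$. Adding the right equations in \eqref{eq:c1} and \eqref{eq:c2} then gives $\omega_{312}=0$. By \eqref{eq:ufd}, the remaining equations hold if and only if
\begin{equation}\label{eq:basis}
(\omega_{211},\omega_{311})=c_1(t_2,t_3),\quad(\omega_{212},\omega_{232})=c_2(t_1,t_3),\quad(\omega_{331},\omega_{332})=c_3(t_1,t_2)
\end{equation}
for some scalars $c_1,c_2,c_3$.

Such weights also satisfy the conditions $C_l(w)=0$ of the fixed equations $l>3$. To see this, note that $x=\sum_j(x^\top a_j^{z_j})\,e_j(z)$ for all $x\in\R^J$ and $z\in B$. Multiplying by $w_z$, summing over $z$ and using $C_j^v(w)=0$ for $j\le3$, we get
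\[
\Bigl(\sum_zw_z\Bigr)x=\sum_{l>3}(x^\top a_l)\,C_l(w).
\]
A nonzero $x\in W$ gives $\sum_zw_z=0$. Since $a_4,\dots,a_J$ are independent, it follows that $C_l(w)=0$ for all $l>3$. Hence $\cN_B$ is described by \eqref{eq:basis} and has dimension three.

\medskip\noindent
\textbf{The slopes.} Suppose that $\tilde\cN_B=\cN_B$, and fix $v\in\{0,1\}$. Define a linear map $L:N_2\otimes N_3\to\R^J$ by
\[
L(\bar a_2^{z_2}\otimes\bar a_3^{z_3})=\Delta_z\,\tilde e_1(z),\qquad z=(v,z_2,z_3),
\]
and let $L_{qm}=L(\eps_q\otimes\eps_m)$. For $p=2,3$, let $\pi_p$ be the coefficient of $\bar a_1^v$ when $\eps_p$ is expanded in the basis $(\bar a_1^0,\bar a_1^1)$.

We have $\pi_2\ne0$. Otherwise $\bar a_1^{1-v}$ would be a multiple of $\eps_2\in N_3$, and the $J$ vectors $a_1^{1-v},a_3^0,a_3^1,a_4,\dots,a_J$ would be dependent. In the same way, $\pi_3\ne0$.

The condition $\tilde C_1^v(w)=0$ reads $\sum_{p,q,m}\pi_p\,\omega_{pqm}L_{qm}=0$. Applied to the three basis vectors in \eqref{eq:basis}, it gives
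\[
(\pi_2t_2+\pi_3t_3)L_{11}=0,\qquad t_1L_{12}+t_3L_{32}=0,\qquad t_1L_{31}+t_2L_{32}=0.
\]
Hence $L_{11}=0$ and, by \eqref{eq:ufd}, $(L_{12},L_{32},L_{31})=\kappa\,(t_3,-t_1,t_2)$ for some $\kappa$. In other words, $L$ is $\kappa$ times the cross product, and $\tilde e_1(z)=\kappa\,e_1(z)$ whenever $z\in B$ and $z_1=v$. Here $\kappa\neq0$, as $\tilde e_1(z)\ne0$.

Every $z$ in the support belongs to a block in which any given instrument varies. By symmetry, $\tilde e_l(z)$ is therefore a nonzero multiple of $e_l(z)$ for all $l$ and $z$. Then $\tilde a_j^{z_j}$ is orthogonal to $e_l(z)$ for all $l\ne j$, so it is a multiple of $a_j^{z_j}$. \qed

\subsection{Theorem \ref{t:generic}}

Part (i) adapts the category argument of \citet{Banach31} for nowhere differentiable functions. We work in the space of all $C^s$ maps and use perturbations supported in a fixed compact set, for which convergence in $C^s$ norm implies convergence in the Whitney topology. It suffices to show that, for a fixed point $y$ and a fixed $\alpha$, both parts of Assumption \ref{a:rank} hold at $y$ on a residual set. We can then intersect over a countable dense set of points and over $\alpha=1/n$, $n\ge1$.

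General position is the nonvanishing of finitely many homogeneous polynomials in $(a_j^v)$, namely determinants in (a) and Gram determinants in (b). None is identically zero, as one sees by taking coordinate vectors. So it holds at $y$ on a dense open set.

Let $H(x)\in\R^n$ collect all derivatives of order $s$ of $r$ at $x$. If Assumption \ref{a:rank}-(ii) fails at $y$, then $r$ belongs, for some integer $M$, to the set $\mathcal B_M$ of maps for which there is a unit vector $\lambda$ with
\[
|\lambda^\top\{H(x)-H(y)\}|\le M|x-y|^\alpha\quad\text{whenever }|x-y|\le1.
\]
This set is closed, by compactness of the unit sphere. We show that its interior is empty.

By mollification, we may start from a map $r$ that is $C^\infty$ near $y$. For $i=1,\dots,n$, let $\chi_i$ be a smooth map supported in the ball of radius $1/2$, whose derivatives of order $s$ at $0$ form the $i$-th coordinate vector of $\R^n$. Let $x_i=y+(i\rho,0,\dots,0)$, and add to $r$ the map
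\[
x\mapsto\rho^{s+\alpha/2}\sum_{i=1}^n\chi_i\bigl((x-x_i)/\rho\bigr).
\]
Its $C^s$ norm is $O(\rho^{\alpha/2})$ as $\rho\to0$. After this perturbation, $\lambda^\top\{H(x_i)-H(y)\}=\rho^{\alpha/2}\lambda_i+O(\rho)$, uniformly over unit vectors $\lambda$. Since $\max_i|\lambda_i|\ge n^{-1/2}$ and $|x_i-y|\le n\rho$, the perturbed map is outside $\mathcal B_M$ for small $\rho$. This proves (i).

\medskip
For (ii), take $g$ in the residual set just constructed, which is dense. Fix one of the countably many pairs $(y,\alpha)$. Each polynomial defining general position, evaluated at $r+cg$, is a polynomial in $c$ with nonzero leading coefficient. It has finitely many roots.

Next, let $\mathcal Q$ be the space of real functions modulo those that are $\alpha$-H\"older at $y$. Let $A_r:\R^n\to\mathcal Q$ map $\lambda$ to the class of $\lambda^\top H$, and define $A_g$ likewise. The map $A_g$ is injective, so it has a linear left inverse $P$. If $A_r+cA_g$ is not injective, then $-c$ is an eigenvalue of the $n\times n$ matrix $PA_r$. Each pair $(y,\alpha)$ thus excludes finitely many values of $c$. \qed

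\subsection{Theorem \ref{t:param}}

We begin with a standard property of analytic sets, and include its short proof.

\begin{lemma}\label{l:strat}
Let $M$ be an analytic manifold, $S\subset M$ the zero set of an analytic map $G$, and $\pi:M\to\R^n$ an analytic map. Then $S$ is a countable union of analytic submanifolds, on each of which $\pi$ has constant rank.
\end{lemma}

\begin{proof}
We use induction on $\dim M$, the case of dimension zero being trivial, and we may work in a connected chart. If $G$ is not identically zero, let $\Phi=|G|^2$. If it is, the open set on which $\pi$ has maximal rank is one of the required submanifolds, and we let $\Phi$ be the sum of the squared minors of that order. (If the maximal rank is zero, we are done.) In both cases, $\Phi$ is a nonzero analytic function that vanishes at the points of $S$ not yet covered. As $\Phi$ vanishes to finite order at each point, these points lie in the countably many hypersurfaces $\{\partial^\beta\Phi=0,\ \nabla\partial^\beta\Phi\ne0\}$. We apply the induction hypothesis to the restrictions of $G$ and $\pi$ to each of them.
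\end{proof}

Let $\mathcal T$ be the open set of vectors $\tau$ of Taylor coefficients of order at most $N$ for which all the $\det R_z$ are positive. By \eqref{eq:density}, the Taylor polynomials of degree $N-1$ of the functions $\log p(\cdot|z)$ at $y$ are an analytic function $E(\tau)$ of $\tau=\tau_N(y)$. Let $\tilde E(\tilde\tau,\theta)$ be the corresponding function when the density is $f_\theta$.

A direction in $\mathcal T$ is a family $\delta=(\delta_j^v)$ of polynomials in $x-y$. The derivative $dE(\tau)\delta$ has, in cell $z$, the Taylor polynomial of
\[
\sum_j\Bigl\{(\partial_j\log f)(r(\cdot,z))\,\delta_j^{z_j}+e_j(z)^\top\nabla\delta_j^{z_j}\Bigr\}.
\]
If $\delta$ is homogeneous of degree $m\in\{1,\dots,N\}$, this polynomial has no term of degree below $m-1$. Its term of degree $m-1$ is $\sum_je_j(z)^\top\nabla\delta_j^{z_j}$, with $e_j(z)$ evaluated at $y$. The same holds for $\tilde E$.

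We choose $N\ge2$ so large that
\begin{equation}\label{eq:count}
(2J+2)\binom{N-1+J}{J}>(2J+1)\binom{N+J}{J}+d.
\end{equation}
This is possible because the ratio of the two binomial coefficients is $N/(N+J)$.

\begin{lemma}\label{l:count}
Suppose that the gradients in $\tau$ are in general position and that the range of $dE(\tau)$ is included in the range of $d\tilde E(\tilde\tau,\theta)$. Then each $\tilde a_j^v$ is a multiple of $a_j^v$.
\end{lemma}

\begin{proof}
As at the end of Appendix \ref{app:slopes}, it suffices to show that $\tilde e_j(z)$ is parallel to $e_j(z)$ for all $j$ and $z$. Suppose that this fails for some $j$ and $z$. Consider a set $B$ of $2J+2$ cells containing $z$, in which $Z_j$ takes $J+1$ values $i$, another instrument takes two values $v=0,1$, and the other instruments are fixed. Write $e(i,v)$ and $\tilde e(i,v)$ for the vectors $e_j$ and $\tilde e_j$ in these cells.

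The directions of these vectors do not depend on $i$. Moreover, $e(i,0)$ and $e(i,1)$ are independent, by general position. By \eqref{eq:ufd}, the quadratic form
\[
q_i=e(i,0)\odot\tilde e(i,1)-e(i,1)\odot\tilde e(i,0)
\]
is therefore nonzero for every $i$.

Let $\mathcal H_m$ be the space of homogeneous polynomials of degree $m$, and consider the operator
\[
\mathcal H_m^2\to\mathcal H_{m-1}^2,\qquad(\delta,\tilde\delta)\mapsto\bigl(e(i,v)^\top\nabla\delta+\tilde e(i,v)^\top\nabla\tilde\delta\bigr)_{v=0,1}.
\]
It is a $2\times2$ matrix of constant-coefficient differential operators, with determinant $q_i(\partial)$. The operator $q_i(\partial)$ maps $\mathcal H_{m+1}$ onto $\mathcal H_{m-1}$, because its adjoint for the inner product $\langle P,Q\rangle=P(\partial)Q(0)$ is multiplication by $q_i$, which is injective. Composing with the adjugate matrix shows that the displayed operator is onto.

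Now, a perturbation of $r_j^i$ or $\tilde r_j^i$ affects only the cells $(i,0)$ and $(i,1)$ of $B$. Restrict $E$ and $\tilde E$ to the cells of $B$. For every $m\le N$ and every element of $\mathcal H_{m-1}^B$, the sum of the ranges of $dE$ and $d\tilde E$ contains this element up to terms of higher degree. By downward induction on $m$, this sum is the whole space of Taylor polynomials, whose dimension is the left-hand side of \eqref{eq:count}. By hypothesis, the sum equals the range of $d\tilde E$.

However, in the cells of $B$, $\tilde E$ depends only on $\theta$ and on the Taylor coefficients of $(J+1)+2+(J-2)=2J+1$ functions. The rank of $d\tilde E$ is thus at most the right-hand side of \eqref{eq:count}, a contradiction.
\end{proof}

We can now prove the theorem. Apply Lemma \ref{l:strat} to
\[
S=\{(\tau,\tilde\tau,\theta)\in\mathcal T\times\mathcal T\times\Theta:\ E(\tau)=\tilde E(\tilde\tau,\theta)\}
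\]
and to the projection $\pi$ on $\tau$. Let $\cX$ consist of the vectors $\tau$ whose gradients are not in general position, together with the images of those submanifolds on which $\pi$ is not a submersion. By the constant rank theorem for analytic maps, $\cX$ is thin.

Let $(\tilde r,f_\theta)$ be observationally equivalent to $(r,f)$, and let $\tau_N(y)\notin\cX$. The point $(\tau_N(y),\tilde\tau_N(y),\theta)$ belongs to $S$, and hence to a submanifold of $S$ on which $\pi$ is a submersion. Every direction $\delta$ then lifts to a tangent vector $(\delta,\tilde\delta,\dot\theta)$ of this submanifold. Differentiating $E=\tilde E$ along it gives $dE\,\delta=d\tilde E\,(\tilde\delta,\dot\theta)$. By Lemma \ref{l:count}, the gradients of the two structures are parallel at $y$. Lemma \ref{l:qq} completes the proof. \qed

\subsection{Theorem \ref{t:analytic}}

Say that $r$ has property (T) if there are no integer $N$, open ball $O\subset\R^J$ and nonzero analytic function $\Phi$, defined on a connected open set containing $\tau_N(O)$, such that $\Phi\circ\tau_N=0$ on $O$.

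\medskip\noindent
\textbf{Property (T) implies identification.} Let $(\tilde r,\tilde f)$ be observationally equivalent to $(r,f)$, with $f$ and $\tilde f$ analytic. Apply Theorem \ref{t:param} to the family consisting of $\tilde f$ alone. Suppose that $\tau_N(y)\in\cX$ for all $y$ in some ball. By Baire's theorem, one of the countably many compact sets that cover $\cX$ contains $\tau_N(O)$ for a smaller ball $O$. This contradicts (T). Hence $\tau_N(y)\notin\cX$ on a dense set, and \eqref{eq:ident} holds.

\medskip\noindent
\textbf{Property (T) is generic.} Fix integers $N$ and $M$, a closed ball $O$ with rational center $y$ and rational radius, and a closed cube $Q$ with rational center and side in the space of Taylor coefficients. Let $P$ be the open complex polydisc with the same center as $Q$ and with radius equal to its side. Let $\mathcal B$ be the set of $r$ such that $\tau_N(O)\subset Q$ and such that some holomorphic function $\Phi$ on $P$ satisfies
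\[
|\Phi|\le1,\qquad\max_Q|\Phi|\ge1/M,\qquad\Phi\circ\tau_N=0\text{ on }O.
\]
Every $r$ that violates (T) belongs to one of these countably many sets, and each of them is closed by Montel's theorem. It remains to show that $\mathcal B$ has empty interior.

We use the following fact. Let $\delta_i=(\delta_{i,1},\dots,\delta_{i,n})$, with $\delta_{i,1}=2^{-i}$ and $\delta_{i,l+1}=\exp(-1/\delta_{i,l})$. If $\Psi$ is a nonzero analytic germ at $0\in\R^n$, then there is an integer $m$ such that $|\Psi(\delta_i)|\ge\delta_{i,n}^m$ for all large $i$. This is clear for $n=1$. For $n>1$, write $\Psi(x)=x_n^k\{\Psi_0(x_1,\dots,x_{n-1})+O(x_n)\}$ with $\Psi_0\neq0$. The claim follows by induction, because $\delta_{i,n}$ is eventually smaller than any power of $\delta_{i,n-1}$.

Polynomials are dense in $C^\infty$ on compact balls. Using a cutoff function, we may thus start from a map $r^0$ that is polynomial near $y$. Let $\tau_N^0$ denote its Taylor coefficients. Take $n$ equal to $J$ plus the dimension of $\tau_N^0$, and split $\delta_i=(\delta_i',\delta_i'')$ with $\delta_i'\in\R^J$. The balls with centers $x_i=y+\delta_i'$ and radii $2^{-i}/8$ are disjoint. On the $i$-th ball, for each $i\ge i_0$, add to $r^0$ the polynomial whose Taylor coefficients at $x_i$ are $\delta_i''$, multiplied by a rescaled cutoff function equal to one near $x_i$. The entries of $\delta_i''$ are at most $\exp(-2^i)$. The total perturbation is therefore smooth, and it tends to zero in every $C^m$ norm as $i_0\to\infty$.

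The resulting map $r$ satisfies $\tau_N(y)=\tau_N^0(y)$ and $\tau_N(x_i)=\tau_N^0(x_i)+\delta_i''$. If it belonged to $\mathcal B$, the analytic germ
\[
\Psi(x',x'')=\Phi\bigl(\tau_N^0(y+x')+x''\bigr)
\]
would vanish at $\delta_i$ for all large $i$, and would thus be zero. Then $\Phi$ would vanish on a real neighborhood of $\tau_N^0(y)$, hence on $P$. This contradicts $\max_Q|\Phi|\ge1/M$. \qed

\subsection{Theorem \ref{t:rich}}

For $z\in\prod_j\cZ_j^0$, we have $\tilde r(\cdot,z)=\varphi\circ r(\cdot,z)$ with $\varphi(u)=(\varphi_j(u_j))_j$. So $\varphi$ is a diffeomorphism with positive Jacobian that maps the distribution of $U$ to that of $\tilde U$.

By symmetry, it suffices to consider $j=1$. Let $z_1\in\cZ_1$ be arbitrary, let $z_l\in\cZ_l^0$ for $l\ge2$, and define $T=\varphi^{-1}\circ\tilde r(\cdot,z)\circ r(\cdot,z)^{-1}$. This diffeomorphism preserves the distribution of $U$ and has the form $T(u)=(T_1(u),u_{-1})$. Its Jacobian $\partial T_1/\partial u_1$ is positive, and $f(T(u))\,\partial T_1/\partial u_1=f(u)$. Integrating with respect to the first coordinate gives
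\[
\int_{-\infty}^{T_1(u)}f(x,u_{-1})\,dx=\int_{-\infty}^{u_1}f(x,u_{-1})\,dx.
\]
Both sides are finite for almost every $u_{-1}$, and $f$ is positive. Hence $T_1(u)=u_1$ almost everywhere, and everywhere by continuity. That is, $\tilde r_1^{z_1}=\varphi_1\circ r_1^{z_1}$. \qed

\end{document}
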